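# Graph isomorphism is fixed-parameter tractable for graphs excluding a topological subgraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that decides isomorphism of $n$-vertex graphs excluding an $h$-vertex graph as a topological subgraph in time $f(h)\,n^{O(1)}$, where $f$ is computable. The best previous bound was $n^{\operatorname{polylog}h}$. In particular, graph isomorphism is fixed-parameter tractable in the maximum degree $\Delta$, where the best previous bound was $n^{O(\log\Delta)}$. The main step is a fixed-parameter algorithm for coset intersection in permutation groups whose composition factors have bounded order.

## 1. Introduction

Babai [2] showed that graph isomorphism can be decided in quasipolynomial time. The following bounds are known for sparse classes.

| Class | Running time | Source |
|---|---|---|
| maximum degree $\Delta$ | polynomial for fixed $\Delta$ | Luks [11] |
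| | $n^{\operatorname{polylog}\Delta}$ | Grohe, Neuen, Schweitzer [6] |
| | $n^{O(\log \Delta)}$ | Hajiaghayi, JafariRaviz [8] |
| no $K_h$ minor | $n^{\operatorname{polylog}h}$ | Grohe, Neuen, Wiebking [7] |
| | $f(h)n^{O(1)}$, $f$ not known to be computable | Lokshtanov, Pilipczuk, Pilipczuk, Saurabh [10] |
| no topological $K_h$ | $n^{f(h)}$ | Grohe, Marx [4] |
| | $n^{\operatorname{polylog}h}$ | Neuen [15] |

Fixed-parameter tractability for the first and third classes is posed as an open problem in [5]; see also [10, 15]. We settle both questions.

**Theorem 1.** There are an absolute constant $c$, a computable function $f$, and a deterministic algorithm that, given $h$ and two $n$-vertex graphs excluding some $h$-vertex graph as a topological subgraph, decides whether they are isomorphic in time $f(h)\,n^c$.

This removes $h$ from the exponent in the main theorem of [15]. Taking $h=\Delta+2$ covers maximum degree $\Delta$. For isomorphism of minor-free graphs, it makes the parameter dependence in [10] computable. Our $f$ and $c$ are large, so the earlier bounds remain preferable unless $h$ is small compared with $n$. We do not address canonization.

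Call a finite group *$d$-restricted* if each of its composition factors has order at most $d$. This class is closed under subgroups, quotients and extensions. Groups in Luks's class $\widehat\Gamma_d$ are $d!$-restricted. A *string* on $\Omega$ is a map from $\Omega$ to an alphabet.

**Theorem 2.** For $d$-restricted subgroups of $\operatorname{Sym}(\Omega)$, the following can be computed deterministically in time $f(d)\cdot(\text{input size})^{O(1)}$, with $f$ computable:

(a) the intersection of two cosets of such groups;

(b) the set of elements of such a group that map one given set of strings onto another.

Part (b) includes string and hypergraph isomorphism. For $\widehat\Gamma_d$, the previous exponents for these problems were $O(\log d)$ [8] and $\operatorname{polylog}d$ [14], respectively.

**Method.** Luks's recursion pays a factor depending on $d$ at each of up to $\log n$ levels. We instead reduce coset intersection in degree $n$ to $f(d)n^{O(1)}$ instances of degree $f(d)n^{4/5}$. This recursion has depth $O(\log\log n)$, so the factors $f(d)$ stay out of the exponent.

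For the reduction, it suffices to find a proper subcoset of the given group $G$ that contains all solutions. We cover the domain by small sets and move up a chief series of $G$. At each step we replace the object to be transported by a weaker one, fixed by the next term of the series but still not by $G$. The failure of $G$-invariance can always be detected by a permutation group of small degree. Recursive calls then compress the new object, so sizes do not grow from step to step.

Lemma 8 adapts the dynamic programming over cosets in [1, 12, 17]. The use of Clifford theory for transporter problems goes back to work of Luks and Miyazaki [13]. Section 7 follows the decomposition strategy of [7, 14, 15]. The main new arguments are in Sections 4–6.

## 2. Preliminaries

Groups act on the left, and logarithms have base 2. Permutation groups are given by generators, and actions by the images of the generators. A *coset* is a left coset of a subgroup, or the empty set. The *transporter*
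$$\operatorname{Tr}_G(x,y)=\{g\in G:gx=y\}$$
is empty or a coset of the stabilizer $G_x$. A $G$-set is *explicit* if its elements are listed.

In Sections 2–6, $G$ is a $d$-restricted permutation group and $d\ge2$. A number is *bounded* if it is at most a computable function of $d$. We write $f(d)$ for such numbers; the function may change between occurrences. An algorithm is *efficient* if it is deterministic and runs in time $f(d)\cdot(\text{input size})^{O(1)}$. All $O$-constants are absolute. Since $a^{\log\log n}=(\log n)^{\log a}$, we have
$$f(d)^{O(\log\log n)}\le f'(d)\,n \tag{1}$$
for a computable $f'$.

We use the following known results.

**(P1)** [9, 19] For permutation groups, the following are computable in polynomial time:

- orders, membership, orbits, block systems and normal closures;
- images, kernels and preimages under explicit actions;
- for $M$ normalized by $J$, the group $M\cap J$ and factorizations of elements of $MJ$;
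- a union of given cosets that is known to be a coset.

For quotients of permutation groups, so are composition series, chief series, centralizers of normal subgroups, coordinates in elementary abelian sections, and the socle with its nonabelian simple factors. In any efficiently computable action, $\operatorname{Tr}_G(x,y)$ can be computed with overhead polynomial in $|Gx|$.

**(P2)** [16] For algebras and modules over finite fields of characteristic $p$, the following are computable deterministically in time polynomial in $p$ and the input size: radicals, simple components, isomorphisms of simple algebras with matrix algebras, composition series, and decompositions of semisimple modules.

**(P3)** [3] There is a bounded $\gamma_0$ such that every primitive $d$-restricted group of degree $m$ has order at most $m^{\gamma_0}$.

**Lemma 3.** (a) Suppose that, whenever $H\le G$ does not fix $x$, we can compute a coset $T$ with $\operatorname{Tr}_H(x,y)\subseteq T\subsetneq H$. Then $G$-transporters can be computed with at most $1+\log|G|$ such calls.

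(b) If $M\trianglelefteq G$ and $Gx=Mx$, then $\operatorname{Tr}_G(x,y)$ can be computed from polynomially many transporters $\operatorname{Tr}_M(x,\cdot)$.

*Proof.* (a) If $H$ fixes $x$ or $T$ is empty, the answer is immediate. If $T=gH'$, then $\operatorname{Tr}_H(x,y)=g\operatorname{Tr}_{H'}(x,g^{-1}y)$, and we continue with $H'$.

(b) For each generator $g$ of $G$, find $m_g\in M$ with $m_gx=gx$. Then $G_x$ is generated by $M_x$ and the elements $m_g^{-1}g$. A coset representative is found in $\operatorname{Tr}_M(x,y)$. ∎

**Lemma 4.** The kernel of a linear or affine action of $G$ over $\mathbb F_p$, $p\le d$, can be computed efficiently.

*Proof.* Affine actions are linear in one more dimension. Maintain a normal subgroup $R$ inside the kernel. If the kernel is larger than $R$, it meets $\operatorname{Soc}(G/R)$ nontrivially. It then contains a nonabelian simple factor, which we can test directly, or it meets the abelian part $E/R$ of the socle nontrivially.

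The image of $E$ on each $E$-composition factor of the module is cyclic of bounded order. So we can pass to the kernel on one factor after another. The remaining group is unitriangular. Clear its matrix entries one at a time, starting next to the diagonal, using subgroups of index at most $p$. This yields the kernel in $E$. Enlarge $R$ and repeat. ∎

In particular, transporters under a group acting by translations are efficiently computable, by Lemma 4 and linear algebra.

## 3. Subgroup chains, sections and probes

The first lemma is a constructive form of a standard argument about primitive linear groups; compare [3, 13].

**Lemma 5.** There is a bounded $\gamma\ge\gamma_0$ with the following property. Given an irreducible $\mathbb F_pG$-module $V$ of dimension $D$, with $p\le d$, we can efficiently either

- find a decomposition $V=V_1\oplus\dots\oplus V_m$, $m\ge2$, whose summands are permuted transitively by $G$, or
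- conclude that the image $H$ of $G$ in $GL(V)$ has order at most $(2D)^\gamma$.

*Proof.* By Lemma 4 we can treat $H$ as a quotient of $G$. Start with $Z=1$ and define $S$ by
$$S/Z=\operatorname{Soc}(H/Z)\cap C_H(Z)/Z.$$
While $Z(S)>Z$, replace $Z$ by $Z(S)$ and recompute $S$. At the end $C_H(S)=Z$. Otherwise $C_H(S)/Z$ would contain a minimal normal subgroup of $H/Z$, and this would lie in $Z(S)/Z$.

Write $S/Z=E/Z\times R_1/Z\times\dots\times R_r/Z$, with $E/Z$ abelian and each $R_i/Z$ nonabelian simple. For $a$ in $E$ or in $R_j$ with $j\ne i$, commutation with $a$ defines a homomorphism $R_i/Z\to Z$, which must be trivial. So $E,R_1,\dots,R_r$ commute pairwise, and $Z(E)=Z$.

If $V$ has more than one isotypic component under $Z$ or under $R=ZR_1\cdots R_r$, Clifford's theorem gives the decomposition. Suppose it does not. We bound $|H|$ in three steps.

*The group $Z$.* It spans a field $k$ of order $p^a$ with $a\le D$, so it is cyclic. Let $q$ be a prime dividing $|Z|$, so $q\le d$, and put $u=p^{2(q-1)}$. The lifting-the-exponent formula gives $v_q(u^a-1)=v_q(u-1)+v_q(a)$. Hence the $q$-part of $|Z|$ is at most $d^{2d}D$, and $|Z|\le(d^{2d}D)^d$.

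*The group $S/Z$.* Coset representatives of $Z$ in $E$ are eigenvectors, with distinct characters, for the conjugation action of $E$ on $\operatorname{End}_kV$. Hence $|E:Z|\le D^2$. The absolutely irreducible constituents of $V$ under $R$ are Galois conjugate, and therefore faithful. Each is a tensor product of faithful modules for the nonabelian groups $R_i$, so $2^r\le D$. Thus $|S/Z|\le D^2d^{\log D}$.

*The group $H$.* The group $S/Z$ is a direct product of minimal normal subgroups $A$ of $H/Z$. For each of them, $A\rtimes(H/C_H(A))$ is primitive on $A$. So (P3) gives $|H:C_H(S/Z)|\le|S/Z|^{\gamma_0}$. Also $|H:C_H(Z)|\le|Z|$. Finally, $(C_H(Z)\cap C_H(S/Z))/Z$ embeds in $\operatorname{Hom}(S/Z,Z)$, which has order at most $|S/Z|$.

Altogether $|H|\le|Z|^2|S/Z|^{\gamma_0+1}\le(2D)^\gamma$ for a bounded $\gamma$. ∎

**Lemma 6.** There is a bounded $b\ge d$ with the following property. Given a quotient $Q$ of $G$, we can efficiently find a subnormal subgroup $Q_0$ of index at most $|Q|^{1/(2\gamma)}$ all of whose chief factors have order at most $b$.

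*Proof.* Put $\epsilon=1/(2\gamma)$. Choose $e_0\ge2$ such that $0.4\,\epsilon\sqrt e\ge\gamma\log(2e)$ for all $e>e_0$, and put $b=d^{e_0}$. The *length* of a chief factor is its number of composition factors.

Start with $Q_0=Q$. Suppose $Q_0$ has a chief factor $A$ of length $e>e_0$. We find a normal subgroup of index at most $(2e)^\gamma$ under which $A$ splits into pieces of length at most $e/2$. If $A$ is nonabelian, $Q_0$ permutes its simple factors transitively. Take the kernel of a primitive action on blocks of these factors, and apply (P3). If $A$ is abelian, apply Lemma 5. Either treat the resulting summands in the same way, or take the centralizer of $A$.

Replace $Q_0$ by this subgroup, intersect the chief series with it, refine the series, and repeat.

Consider the potential $\sum\epsilon e(1-e^{-1/2})$, summed over the lengths $e$ of the chief factors. It is nonnegative and initially at most $\epsilon\log|Q|$. Splitting or discarding a factor never increases it. The step above decreases it by at least $\epsilon(\sqrt2-1)\sqrt e\ge\gamma\log(2e)$. So the logarithm of the total index is at most $\epsilon\log|Q|$. ∎

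The numbers $\gamma$ and $b$ are now fixed.

**Lemma 7.** Given $K\le G$ of index $\nu$, we can find a chain $G=G_0>\dots>G_r$ with
$$G_r\le K,\qquad |G_{j-1}:G_j|\le b,\qquad |G:G_r|\le\nu^{3/2}.$$
The algorithm is efficient if $\nu$ counts towards the input size.

*Proof.* Assume $K\neq G$. Using blocks in $G/K$, find a maximal subgroup $K_1\ge K$, of index $m$ and with core $R$. By (P3), $|G/R|\le m^\gamma$. Lemma 6 gives a subnormal subgroup $G'\geq R$ of index at most $\sqrt m$, and a series $R=N_0\le\dots\le N_s=G'$ of normal subgroups of $G'$ with factors of order at most $b$.

Descend from $G$ to $G'$ along a composition series. With $P=K_1\cap G'$, continue along $N_sP\ge\dots\ge N_0P=P$. All steps have index at most $b$, and $|G:P|\le m^{3/2}$. Since $|P:P\cap K|\le\nu/m$, induction finishes the proof. ∎

For $K\le G$, a *$K$-section* is a subset of $G$ whose intersection with each left coset of $K$ is a coset, possibly empty. It is given by listing these $|G:K|$ *parts*. The group $G$ acts on $K$-sections by left multiplication, and it fixes only $\emptyset$ and $G$.

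An *intersection oracle for $G$* returns the intersection of two cosets contained in $G$.

**Lemma 8.** With an intersection oracle for $G$, we can efficiently compute transporters of $K$-sections, and transporters of subsets of an explicit $G$-set.

*Proof.* Let $x,y$ be $K$-sections, and take the chain of Lemma 7. For left cosets $U,U'$ of $G_j$, define the coset
$$T(U,U')=\{g\in G: gU=U',\ g(x\cap U)=y\cap U'\}.$$
We tabulate these for $j=r,\dots,0$. There are at most $\nu^3$ entries for each $j$, and $T(G,G)$ is the answer.

Let $j=r$. Then $x\cap U$ and $y\cap U'$ are cosets, which the oracle finds. If both are empty, the entry is $U'U^{-1}$. If they are $aJ$ and $a'J$ for the same subgroup $J$, the entry is $a'Ja^{-1}$. Otherwise it is empty.

Let $j<r$. Split $U$ and $U'$ into cosets $U_i$ and $U_i'$ of $G_{j+1}$. Then
$$T(U,U')=\bigcup_\pi\bigcap_iT(U_i,U'_{\pi(i)}),$$
where $\pi$ ranges over at most $b!$ bijections.

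A subset $x$ of an orbit $G\omega$ corresponds to the $G_\omega$-section $\{g:g\omega\in x\}$. For several orbits, intersect the answers. ∎

Let $x$ be a point of a $G$-set, which need not be explicit. A *probe for $(G,x)$* is a subgroup $K\le G$ together with a $K$-equivariant map $\rho$ on this set that is **not constant on $Gx$**. We allow a value $\bot$, meaning "undefined", which every group fixes and every subsequent map preserves.

Probes compose. If $(K,\rho)$ is a probe for $(G,x)$ and $(K',\rho')$ is a probe for $(K,\rho(x))$, then $(K',\rho'\rho)$ is a probe for $(G,x)$.

**Lemma 9.** Let $(K,\rho)$ be a probe for $(G,x)$. Put $J=K_{\rho(x)}$ and
$$\Phi(z)=\{g\in G:\rho(g^{-1}z)=\rho(x)\}.$$
Then $\Phi$ is $G$-equivariant, each $\Phi(z)$ is a $K$-section whose nonempty parts are cosets of $J$, and $\emptyset\ne\Phi(x)\ne G$. Computing $\Phi(z)$ takes $|G:K|$ evaluations of $\rho$ and of $\operatorname{Tr}_K(\rho(x),\cdot)$.

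*Proof.* We have $\Phi(gz)=g\Phi(z)$ and $\Phi(z)\cap gK=g\operatorname{Tr}_K(\rho(x),\rho(g^{-1}z))$. Also $1\in\Phi(x)$, and $\Phi(x)\ne G$ because $\rho$ is not constant on $Gx$. ∎

## 4. Affine actions

**Proposition 10.** Let $G$ act affinely on $\mathbb F_p^D$, with $p\le d$. With an intersection oracle for $G$, transporters of points can be computed efficiently.

*Proof.* Call a probe $(K,\rho)$ for $(G,x)$ *solved* if $\rho$ and $\operatorname{Tr}_K(\rho(x),\cdot)$ can be evaluated efficiently. By Lemmas 3(a), 8 and 9, it suffices to construct a solved probe of index at most $f(d)D^{O(1)}$ for every non-fixed point $x$.

We start with $(G,\mathrm{id})$ and compose probes. We write $K$ for the current group and $v$ for the current image of $x$. A probe whose orbit $Kv$ has bounded size is solved by (P1). In particular, we stop whenever $K$ fixes $v$, so below we always assume it does not.

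We use the following operation repeatedly.

*Simplification.* Let $v$ lie in an affine space. Replace this space by the affine span of $Kv$, sending other points to $\bot$. Then factor out a maximal submodule of the direction space. The resulting affine space $A$ is spanned by $Kv$, and its direction space $V$ is irreducible.

The elements of $K$ that are trivial on $V$ act on $A$ by translations, and these translations form a submodule of $V$. If this submodule is nonzero, it is transitive on $A$, and the probe is solved by Lemma 3(b). So we may assume that $K$ has the same kernel on $A$ and on $V$.

**Initial phase.** Simplify and apply Lemma 5. If it gives $V=V_1\oplus\dots\oplus V_m$, pass to the stabilizer of $V_1$ and to $A/(V_2+\dots+V_m)$, and repeat. This is a probe because $Kv$ spans $A$. Its index is $m$ and it divides the dimension by $m$, so these steps have total index at most $D$.

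Eventually the group induced on $A$ has order at most $(2D)^\gamma$. By Lemma 6, at a further index of at most $\sqrt{2D}$, we obtain a series
$$N_0\le N_1\le\dots\le N_s=K \tag{2}$$
of normal subgroups of $K$, where $N_0$ acts trivially and $|N_i:N_{i-1}|\le b$.

We now proceed in rounds. A round starts with an affine action and a series (2) whose factors have order at most $\beta=b\cdot b!$. Whenever $K$ shrinks, we intersect the series with it.

**Step 1: make the action linear.** Simplify. Let $R$ be the group induced on $A$ by the first $N_i$ that acts nontrivially, so $|R|\le\beta$. Choose $1\ne h\in R$. Let $K'\trianglelefteq K$ be the subgroup centralizing $R$, which has bounded index.

The map $z\mapsto hz-z$ from $A$ to $V$ is $K'$-equivariant. It is affine with nonzero linear part, so it is not constant on $Kv$. Pass to this probe. By Clifford's theorem, $V$ is semisimple under $K'$. Project onto an irreducible summand in which the component of $v$ is not fixed.

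**Step 2: remove centres.** Now $v$ is a non-fixed vector in an irreducible $\mathbb F_pK$-module $V$. Let $k=\operatorname{End}_KV$, a finite field. Let $A_i$ be the $k$-span of $N_i$ in $\operatorname{End}_kV$. Each $A_i$ is semisimple, $A_0=k$, and $A_s=\operatorname{End}_kV$.

Suppose the centre $C$ of some $A_i$ has $k$-dimension $m>1$. The group $K$ permutes the primitive idempotents of $C$ transitively. Choose one of them, $\varepsilon$, and let $K'$ be the centralizer in $K$ of the field $k'=\varepsilon C$. Then
$$|K:K'|\le m,\qquad \dim_{k'}\varepsilon V=(\dim_kV)/m.$$
The differences $gv-v$ span $V$, so $(K',z\mapsto\varepsilon z)$ is a probe. The stabilizer of $\varepsilon$ is irreducible on $\varepsilon V$ and contains $K'$ as a normal subgroup. So $\varepsilon V$ is semisimple under $K'$. Project onto an irreducible summand as before, and repeat Step 2.

**Step 3: decompose as a tensor product.** Now every $A_i$ is a full matrix algebra over $k$. Put $e=\dim_kV$.

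If $e=1$, identify $V$ with $k$. Then $K$ acts through a cyclic group of some order $o>1$. For a prime $q\mid o$, the map $z\mapsto z^{o/q}$ is a probe with an orbit of size $q\le d$. So assume $e>1$.

The centralizer of $A_{i-1}$ in $A_i$ is again a full matrix algebra. This gives a decomposition
$$V=U_1\otimes_k\dots\otimes_kU_s,\qquad A_i=\operatorname{End}_k(U_1\otimes\dots\otimes U_i)\otimes1.$$
The group $K$ normalizes each $\operatorname{End}_kU_i$. By the Skolem–Noether theorem, every $g\in K$ acts as $g_1\otimes\dots\otimes g_s$, with each $g_i$ determined up to a scalar.

Let $R$ be the image of $N_i$ in $PGL(U_i)$. Since $N_{i-1}$ is scalar on $U_i$, we have $|R|\le a:=|N_i:N_{i-1}|$. An element of $K$ centralizing $R$ conjugates each map $g_i$, $g\in N_i$, to a scalar multiple of itself. These scalars form a character of $R$. The character determines the image of the element in $PGL(U_i)$, because the maps $g_i$ span $\operatorname{End}_kU_i$. Therefore
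$$|\text{image of }K\text{ in }PGL(U_i)|\le a\cdot a!. \tag{3}$$

**Step 4: pass to an operator on half of the factors.** Put $c=\lfloor s/2\rfloor$. One of $U_1\otimes\dots\otimes U_c$ and $U_{c+1}\otimes\dots\otimes U_s$ has dimension at least $\sqrt e$. Call it the *large half*. List the factors as $U_1,U_2,\dots$ in the first case and as $U_s,U_{s-1},\dots$ in the second. Let $W_i$ be the product of the first $i$ listed factors.

The group $K$ acts on the subspaces of $W_i$. It fixes no proper nonzero subspace, since $V$ is irreducible.

Take the least $i$ with $\dim W_i>\sqrt e$. Send a tensor in $V$ to the subspace of $W_i$ spanned by its contractions along the remaining factors. For $v$ this gives a subspace $P$ with $0<\dim P<\sqrt e$. So this map is a probe.

Given a proper nonzero subspace $P\le W_i$, write $W_i=W\otimes U$ with $W=W_{i-1}$. Let $K'$ be the kernel of $K\to PGL(U)$, which has bounded index by (3). Define the algebra
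$$E(P)=\{a\in\operatorname{End}_kW:(a\otimes1)P\subseteq P\}.$$
Apply the first of the following cases that holds.

1. *$K'$ fixes $P$.* Then the orbit of $P$ is bounded, and the probe is solved. This case always holds when $\dim W=1$.

2. *$E(P)$ has nonzero radical.* The map $P\mapsto(\operatorname{rad}E(P))W$ is $K$-equivariant and gives a proper nonzero subspace of $W$. Pass to this probe and repeat the case distinction with $i-1$.

3. *$E(P)$ is semisimple.* Some $g\in K'$ moves $P$, so its factor $g_W$ on $W$ is not in $E(P)$. By the double centralizer theorem, some $T\in\operatorname{End}_kW$ commutes with $E(P)$ but not with $g_W$. For a subspace $P'\le W_i$, consider the following linear system in the unknown $T'\in\operatorname{End}_kW$:
$$T'a=aT\quad\text{for all }a\in\operatorname{End}_kW\text{ with }(a\otimes1)P\subseteq P'.$$
Let $\tau(P')$ be its solution if there is exactly one, and $\bot$ otherwise. Replacing $P'$ by $g'P'$, with $g'\in K'$, multiplies the space of admissible $a$ on the left by $g'_W$. Hence $\tau$ is $K'$-equivariant, where $K'$ acts on operators by conjugation. Since $1\in E(P)$, we have $\tau(P)=T$, and $g$ moves $T$. Pass to the probe $(K',\tau)$. This ends the round.

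The new space is $\operatorname{End}_kW$, and its $k$-dimension is at most $e$. The algebras $\operatorname{End}_kW_j$ form a chain and $\dim W\le\sqrt e$. So $\operatorname{End}_kW$ is contained in the endomorphism algebra of the large half.

**Number of rounds.** In the first round, at most $\log D$ of the $U_i$ have dimension greater than one. By (3), the new action factors through a homomorphism
$$\psi:K\to Q_1\times\dots\times Q_s,$$
where now $s\le\log D$ and $|Q_i|\le\beta$. In every later round we use the series $N_i=\psi^{-1}(Q_1\times\dots\times Q_i)$.

In such a round, an element whose first $c$ coordinates are trivial commutes with $N_c$ modulo $\ker\psi$. It therefore centralizes $\operatorname{End}_k(U_1\otimes\dots\otimes U_c)$. An element whose last $s-c$ coordinates are trivial lies in $N_c$. It therefore centralizes $\operatorname{End}_k(U_{c+1}\otimes\dots\otimes U_s)$.

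So the next action factors through at most $\lceil s/2\rceil$ of the same groups $Q_i$, and we discard the others. Once $s\le1$, the orbit is bounded. There are thus $O(1+\log\log 2D)$ rounds.

**Total index.** Define the *absolute degree* of a module as the largest dimension of a composition factor over $\overline{\mathbb F}_p$. It does not increase under passing to subgroups or subquotients. It is at most $\dim_kV$ for a $k$-linear action, with equality when $V$ is irreducible and $k=\operatorname{End}_KV$.

So the absolute degree never increases from one module in the construction to the next, and an iteration of Step 2 divides it by at least $m$. Step 2 therefore has total index at most $D$ over all rounds. The other steps have bounded index in each round. By (1), the final index is at most $f(d)D^{O(1)}$.

All modules passed to have $\mathbb F_p$-dimension at most $D$. Each step, and each map in the composition, is efficient by (P1), (P2) and Lemma 4. ∎

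## 5. Reducing the degree

**Proposition 11.** Let $G\le\operatorname{Sym}(\Omega)$, $|\Omega|=n$, and $x_0,y_0\subseteq\Omega^2$. Then $\operatorname{Tr}_G(x_0,y_0)$ can be computed efficiently using intersection oracles for $d$-restricted groups of degree at most $f(d)n^{4/5}$.

Call such a degree *small*. By Lemma 3(a), we may assume that $G$ does not fix $x_0$, and we only need a proper subcoset of $G$ containing $\operatorname{Tr}_G(x_0,y_0)$.

A *relaxation* is a pair $(x,y)$ of points in a $G$-set such that $G$ does not fix $x$ and $\operatorname{Tr}_G(x_0,y_0)\subseteq\operatorname{Tr}_G(x,y)$. An equivariant map sends a relaxation to a relaxation, provided the image of $x$ is not fixed.

We *finish* as soon as we compute the transporter of some relaxation. In particular, we finish if $y$ lies outside a known invariant set containing $x$. So our maps need only be defined on such a set.

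### 5.1 A covering

We first construct a $G$-invariant family $\mathcal B$ of subsets that covers $\Omega$, with
$$|\mathcal B|\le(b+2)n^{3/4},\qquad |B|\le2n^{3/4}\quad(B\in\mathcal B).$$

Pack the orbits of size at most $n^{3/4}$ greedily into at most $n^{1/4}+1$ sets. For a larger orbit $O=G\omega$, apply Lemma 7 to $G_\omega$. Take the first $j$ with $|G_j\omega|\le n^{3/4}$, and include all translates of $G_j\omega$. Since $|G_{j-1}:G_r|>n^{3/4}$, the number of translates is at most
$$b|O|^{3/2}n^{-3/4}\le b|O|n^{-1/4}.$$
Summing over the orbits gives the bound on $|\mathcal B|$.

Let $N$ be the kernel of the action of $G$ on $\mathcal B$. Let $N_B\trianglelefteq N$ be the pointwise stabilizer of $B$ in $N$, so $\bigcap_BN_B=1$. For a tuple $t=(B_1,\dots,B_k)$, let $G_t$ be its stabilizer and put $N_t=\bigcap_iN_{B_i}$. The group $G_t/N_t$ acts faithfully on $\mathcal B\sqcup\bigcup_iB_i$. For $k\le8$ this action has small degree.

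**Lemma 12.** Every chief factor of $N$ is centralized by some $N_B$.

*Proof.* Enumerate $\mathcal B$ and put $L_i=N_{B_1}\cap\dots\cap N_{B_i}$, with $L_0=N$. This is a normal series from $N$ to $1$, and $[L_{i-1},N_{B_i}]\le L_i$. Apply the Jordan–Hölder theorem for groups with operators. ∎

### 5.2 States

Let $L\trianglelefteq G$ with $L\le N$. An *$L$-state* consists of subgroups $J\le K\le G$ satisfying
$$L\le J,\qquad N\le K,\qquad |G:K|\le|\mathcal B|^8,$$
together with a relaxation $(x,y)$ made of $K$-sections whose nonempty parts are cosets of $J$. Every state has size $f(d)n^{O(1)}$, however it was obtained.

Lemma 9 gives the following.

> $(\ast)$ Let $(x,y)$ be a relaxation in which $L$ fixes $x$. Let $(G_t,\rho)$ be a probe for $(G,x)$, where $t$ has at most eight entries. If we can evaluate $\rho$ and $\operatorname{Tr}_{G_t}(\rho(x),\cdot)$, then we can compute an $L$-state.

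Call a $G$-set *$k$-local* if each of its points is fixed by $N_t$ for some $t\in\mathcal B^k$.

**Lemma 13.** Let $(x,y)$ be a relaxation made of subsets of an explicit $8$-local $G$-set $Z$, and suppose $x$ is $L$-invariant. Then we can compute an $L$-state.

*Proof.* Choose a generator $g$ with $gx\ne x$ and a point at which these two sets differ. Choose $t\in\mathcal B^8$ such that $N_t$ fixes this point. Let $Z_t$ be the set of all fixed points of $N_t$. Then $(G_t,z\mapsto z\cap Z_t)$ is a probe. The action on $Z_t$ factors through $G_t/N_t$, which has small degree. Apply Lemma 8 to that group, take preimages, and use $(\ast)$. ∎

Since $\Omega^2$ is $2$-local, we obtain a $1$-state. The central step is the following.

**Lemma 14.** Let $M/L$ be a chief factor of $G$ with $M\le N$. Given an $L$-state, we can efficiently, using the oracles, either finish or compute an $M$-state.

This implies Proposition 11. Apply Lemma 14 along a chief series of $G$ through $N$, at most $\log n!$ times. If we have not finished, we reach an $N$-state. Its sections are preimages of $(K/N)$-sections of $G/N\le\operatorname{Sym}(\mathcal B)$. This group has small degree, so we finish by Lemma 8.

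We now prove Lemma 14. If $xM\ne G$, then $(xM,yM)$ is an $M$-state with subgroups $JM\le K$. So assume $xM=G$. Then $x$ meets every coset of $K$, and $MJ=K\ne J$.

For $u\in I:=G/K$, let $X_u$ be the set of left cosets of $J$ inside $u$. The group $N$ fixes each $u$, the group $M$ is transitive on each $X_u$, and $L$ acts trivially. We regard $x$ and $y$ as points of the $G$-set
$$X=\prod_{u\in I}X_u.$$
Let $M_u<M$ be the stabilizer of $x_u$. By (P1), we can compute $M_u$ and the identification of $X_u$ with $M/M_u$.

### 5.3 Abelian chief factors

Suppose $M/L$ is an elementary abelian $p$-group, so $p\le d$. Then $X$ is an affine space with direction space $\bigoplus_uM/M_u$. The group $G$ acts affinely, and $M$ acts by translations. Each $M_u$ is normal in $N$, so the $N$-composition factors of the direction space are chief factors of $N$.

Let $\bar x,\bar y$ be the images of $x,y$ in the affine space $X/M$. If $G$ fixes $\bar x$, then $Gx=Mx$, and we finish by Lemma 3(b).

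Otherwise $(\bar x,\bar y)$ is a relaxation in which $M$ fixes $\bar x$. Let $A$ be the affine span of $G\bar x$, with direction space $V\ne0$. Lemma 12, applied to an irreducible $N$-quotient of $V$, shows that $[V,N_B]\ne V$ for some $B$. Choose a maximal $G_B$-submodule $V'$ of $V$ containing $[V,N_B]$. The projection $A\to A/V'$ is a probe with group $G_B$.

The group $N_B$ acts on $A/V'$ by translations. These form a $G_B$-submodule of the irreducible module $V/V'$, so $N_B$ acts either transitively or trivially. If it is transitive, $G_B$-transporters are computable by Lemma 3(b). If it is trivial, they are computable by Proposition 10 applied to $G_B/N_B$, which has small degree. In both cases $(\ast)$ gives an $M$-state.

### 5.4 Nonabelian chief factors

Now let $M/L=\prod_{F\in\mathcal F}F$, where each $F$ is nonabelian simple of order at most $d$. Let $\mathcal F_B$ be the set of factors centralized by $N_B$.

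The product of the $N$-conjugates of a factor is a chief factor of $N$. So by Lemma 12, the sets $\mathcal F_B$ cover $\mathcal F$. The product of the factors in $\mathcal F_B$ has trivial centre, so it meets $N_BL/L$ trivially. Hence
$$|\mathcal F_B|\le\log|N:N_B|\le\log(|B|!)=O(n^{3/4}\log n). \tag{4}$$

A *bundle* consists of explicit $G$-sets $Z$ and $Y$, with equivariant maps $Z\to Y$ and $Y\to\mathcal F$, $w\mapsto F(w)$, such that

- $Z$ is $4$-local;
- $M$ acts trivially on $Y$;
- $M$ acts on the fibre $Z_w$ through the projection $M\to F(w)$.

A *selection* is a subset $z\subseteq Z$ that has exactly one point $z_w$ in each fibre.

**Lemma 15.** Given a relaxation $(x,y)$ made of selections of a bundle, we can finish or compute an $M$-state.

*Proof.* The map $z\mapsto\hat z=\bigcup_{m\in M}m(z\times z)$ is $G$-equivariant. Its values are $M$-invariant subsets of the $8$-local set $Z^2$. If $\hat x$ is not $G$-invariant, apply Lemma 13. So assume that it is.

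Let $Y_F=\{w:F(w)=F\}$. Let $C_F$ be the set of tuples $(z_w)_{w\in Y_F}$ such that $z_w\in Z_w$ and $(z_w,z_{w'})\in\hat x$ for all $w,w'\in Y_F$. The last condition says that $(z_w,z_{w'})$ lies in the $F$-orbit of $(x_w,x_{w'})$.

Thus $z_w$ has at most $d$ possible values. Moreover, $z_w$ determines $z_{w'}$ whenever $x_w$ and $x_{w'}$ have the same stabilizer in $F$. There are at most $2^d$ stabilizers. So $|C_F|\le d^{2^d}$, and we can list $C_F$.

Since $\hat x$ is invariant, $C=\bigsqcup_FC_F$ is a $G$-set. A selection $z$ with $\hat z=\hat x$ has restrictions $z_F\in C_F$. Let $\tilde z\subseteq C$ be the union of the orbits $Fz_F$. The map $z\mapsto\tilde z$ is equivariant, and $\tilde z$ is $M$-invariant.

If $\tilde x$ is $G$-invariant, then $(gx)_F\in Fx_F$ for all $g$ and $F$. The factors act independently, so $Gx=Mx$. Transporters under $M$ are computed factor by factor, and we finish by Lemma 3(b).

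Otherwise $(\tilde x,\tilde y)$ is a relaxation. The sets $C_B=\bigsqcup_{F\in\mathcal F_B}C_F$ cover $C$. So for some $B$, intersection with $C_B$ is a probe with group $G_B$. By (4), the group induced on $C_B$ has small degree. Apply Lemma 8 to it and use $(\ast)$. ∎

It remains to obtain a bundle from $X$. There are two cases.

**Case 1: some $M_u$ does not project onto some $F$.** Let $M_{\ne F}$ be the kernel of $M\to F$. Put
$$Y=\{(u,F,B,B'):u\in I,\ B,B'\in\mathcal B,\ F\in\mathcal F_B\}.$$
For $w=(u,F,B,B')$, put $F(w)=F$, and let $Z_w$ be the set of orbits of $M_{\ne F}(N_B\cap N_{B'})$ on $X_u$.

This is a bundle, and $Z$ is even $2$-local. Each fibre is a transitive $F$-set. It can be listed as a quotient of the set $P$ of $M_{\ne F}$-orbits on $X_u$, which has at most $d$ elements. Every point of $X$ determines a selection, equivariantly.

We claim that some fibre has more than one point. Choose $u,F$ as in the case assumption, so that $|P|>1$, and choose $B$ with $F\in\mathcal F_B$. If $N_B$ is intransitive on $P$, take $B'=B$.

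Otherwise $N_B$ and $F$ induce commuting transitive groups on $P$. These groups are regular and isomorphic, so the image of $N_B$ is nonabelian simple. If two normal subgroups of $N_B$ map onto this image, then so does their commutator, and hence their intersection. The normal subgroups $N_B\cap N_{B'}$ have trivial intersection. So one of them acts trivially on $P$, which proves the claim.

Thus $M$ fixes no selection. The selections determined by $x$ and $y$ form a relaxation, and Lemma 15 applies.

**Case 2: every $M_u$ projects onto every $F$.** By Scott's lemma [18], a proper subdirect product of nonabelian simple groups projects, on some pair of factors, to the graph of an isomorphism. Let $E$ be the set of triples $(u,F,F')$ with $F\ne F'$ for which $M_u$ has such a projection. Then $E$ is nonempty. It is $G$-invariant, because the stabilizers of the points of $X_u$ are conjugate in $M$. View $E$ as a symmetric directed multigraph on $\mathcal F$.

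For $z\in X$ and $e=(u,F,F')\in E$, the stabilizer of $z_u$ in $M$ defines an isomorphism $\alpha_e(z):F\to F'$. Reversed edges receive inverse isomorphisms. The labelling $\alpha(z)$ depends equivariantly on $z$. An element $(m_F)_F$ of $M/L$ changes $\alpha_e$ to
$$\operatorname{inn}(m_{F'})\,\alpha_e\,\operatorname{inn}(m_F)^{-1},$$
where $\operatorname{inn}$ denotes the inner automorphism. So $M$ does not fix $\alpha(x)$, and $(\alpha(x),\alpha(y))$ is a relaxation. Also, for any $z,z'\in X$, the labels $\alpha_e(z)$ and $\alpha_e(z')$ differ by an inner automorphism.

The *value* of a walk is the composition of its labels. A labelling is *flat* if all closed walks have value $1$.

*Suppose $\alpha(x)$ is flat.* Then $g\alpha(x)=\alpha(gx)$ is flat for every $g\in G$. Choosing the coordinates $m_F$ successively along a spanning forest, we can make $m\alpha(x)$ agree with $g\alpha(x)$ on that forest. By flatness they then agree everywhere. Hence $G\alpha(x)=M\alpha(x)$.

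An element of $M/L$ carrying $\alpha(x)$ to a given labelling is determined on each connected component by one coordinate. So $M$-transporters are computed by trying at most $d$ values for each component separately. We finish by Lemma 3(b).

*Suppose $\alpha(x)$ is not flat.* Let $\ell\ge1$ be least such that two walks of length at most $\ell$ with the same ends have different values. We have $\ell\le|\mathcal F|$, and we find $\ell$ by tabulating values of walks by length. We restrict to the invariant set of labellings with this same $\ell$.

For each ordered pair $(F,F')$ at distance less than $\ell$, including $F=F'$, add an auxiliary edge. Label it by the common value of the walks of length less than $\ell$ from $F$ to $F'$. Every walk of length at most $\ell$ has the value of a two-step walk with the same ends in the enlarged graph. Hence some closed four-step walk has value different from $1$.

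Let $Y$ be the set of closed four-step walks in the enlarged graph. Let $F(w)$ be the starting point of $w$, and put $Z_w=\operatorname{Aut}(F(w))$. This is a bundle. To see that it is $4$-local, choose for each of the four factors on $w$ some $N_B$ centralizing it, and recall that $N$ acts trivially on $I$.

The values of the walks form a selection that depends equivariantly on the labelling. A nonidentity automorphism of a nonabelian simple group does not commute with all inner automorphisms. So $M$ does not fix the selection of $\alpha(x)$, and Lemma 15 applies.

We have $|I|\le|\mathcal B|^8$ and $|\mathcal F|\le\log n!$. So all dimensions and explicit sets in Sections 5.3 and 5.4 have size $f(d)n^{O(1)}$. This proves Lemma 14 and Proposition 11. ∎

### 5.5 Proof of Theorem 2(a)

To intersect $\sigma G_1$ and $\tau G_2$, let $G_1\times G_2$ act on two copies of $\Omega$. The pair $(g_1,g_2)$ sends the graph of a permutation $\pi$ to the graph of $g_2\pi g_1^{-1}$. Moreover, $\sigma g_1=\tau g_2$ holds exactly when $g_2g_1^{-1}=\tau^{-1}\sigma$. So the intersection is obtained from one transporter of binary relations on $2n$ points.

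Reduce generating sets to size $O(n^2)$ before each call. Let $T(n)$ be the worst-case time for degree at most $n$. Proposition 11 gives
$$T(n)\le a\,n^{c_0}\,T(a\,n^{4/5})$$
for a bounded $a\geq 2$ and an absolute constant $c_0$.

For $n\le a^{30}$, use brute force. For larger $n$ we have $an^{4/5}\le n^{5/6}$. The recursion therefore has depth $O(\log\log n)$, and (1) gives
$$T(n)\le f(d)\,a^{O(\log\log n)}\,n^{c_0\sum_{i\ge0}(5/6)^i}\le f'(d)\,n^{6c_0+1}.\qquad∎$$

## 6. Sets of strings

*Proof of Theorem 2(b).* By part (a) and Lemma 8, transporters of subsets of explicit $G$-sets are efficiently computable.

Let $x$ be a set of $m$ strings on $n$ points that is not $G$-invariant. Choose $e\in x$ with $Ge\not\subseteq x$. For a $G$-orbit $Y$ of partial strings, define the equivariant map
$$z\mapsto z^Y=\{u\in Y:u\text{ is a restriction of a member of }z\}.$$
By Lemma 3(a), it suffices to find such an orbit of size $f(d)(nm)^{O(1)}$ with $\emptyset\ne x^Y\ne Y$.

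Put $a=b!\,n^{3/2}$ and $q=am$. For $H\le G$ and an $H$-invariant set $W$, call $(H,W)$ *large* if the $H$-orbit of $e|_W$ has more than $b!\,q$ elements. This can be tested by enumerating the orbit up to that size. If $(G,\Omega)$ is not large, take $Y=Ge$.

Otherwise we find a subgroup $K$ of index at most $a$ and $K$-invariant sets $W_1,\dots,W_s$ with two properties: no $(K,W_i)$ is large, and the $K$-orbit of $e$ restricted to $\bigcup_iW_i$ has more than $q$ elements.

If no orbit $O$ makes $(G,O)$ large, take $K=G$ and its orbits. If $(G,G\omega)$ is large, apply Lemma 7 to $G_\omega$. The left cosets of the groups in the chain form a tree. Associate with the node $gG_j$ the pair $(gG_jg^{-1},gG_j\omega)$. The root is large and the leaves are not, so some large node has no large child. Let $K$ be the subgroup of that node's group fixing all its children; it has index at most $b!$ in that group. Let the $W_i$ be the sets of the children.

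Let $W$ be the first union $W_1\cup\dots\cup W_i$ for which the $K$-orbit of $e|_W$ has more than $q$ elements. Orbit sizes are submultiplicative under unions, so this orbit has at most $b!\,q^2$ elements. Let $Y$ be the $G$-orbit of $e|_W$. Then $q<|Y|\le a\,b!\,q^2$. The set $W$ has at most $a$ translates, so
$$0<|x^Y|\le am=q<|Y|.\qquad∎$$

## 7. Graphs excluding a topological subgraph

### 7.1 Closures

Let $H$ be a graph with a colouring $\chi$ of ordered vertex pairs that records at least equality and adjacency. Let $X\subseteq V(H)$ and $t\geq 2$. Start from the partition by the colours $\chi(v,v)$, with every vertex of $X$ made a singleton. Alternate the following two operations.

- *Refinement.* Two vertices of a class stay together if, for every class $P$, they have the same multiset $\{\!\{(\chi(v,w),\chi(w,v)):w\in P\}\!\}$.
- *Splitting.* Every class of size at most $t$ is split into singletons.

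The result is the coarsest refinement of the initial partition that is stable under both operations. The *closure* $\operatorname{cl}_t^{H,\chi}(X)$ is the set of vertices in its singleton classes. The closure is idempotent, and it is monotone in $X$ and under refining $\chi$. We omit $\chi$ when it records only equality and adjacency.

A graph excluding some $h$-vertex graph as a topological subgraph also excludes $K_h$. For a suitable $t=O(h^5)$, the following hold for all graphs $H$ with no topological $K_h$.

**(G1)** [7, Theorem 4.1] For every $X$, each component of $H-\operatorname{cl}_t^H(X)$ has fewer than $h$ neighbours in $H$.

**(G2)** [15, Corollary 4.2] If $H$ is connected, one can compute in polynomial time an isomorphism-invariant pair colouring $\chi$ and an isomorphism-invariant nonempty set $X$ such that $X\subseteq\operatorname{cl}_t^{H,\chi}(v)$ for all $v\in X$.

The next lemma is the argument of [14], with Theorem 2 as the subroutine.

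**Lemma 16.** Let $(H_i,\chi_i)$, $i=1,2$, be pair-coloured graphs on at most $n$ vertices. Let $v_i\in V(H_i)$ and $D_i=\operatorname{cl}_t^{H_i,\chi_i}(v_i)$. In time $f(t)n^{O(1)}$ we can compute a possibly empty coset of bijections $D_1\to D_2$, whose group is $t!$-restricted, that contains the restriction of every isomorphism sending $v_1$ to $v_2$.

*Proof.* Run the two closure computations in step. Maintain a coset of bijections between the two current sets of classes that contains all bijections induced by such isomorphisms. Initially the classes are named by their colours, so there is at most one candidate.

In a refinement step, describe each new class by a string on the old classes. Its entry at $P$ records whether the new class lies in $P$, together with the multiset used in the refinement. Distinct new classes have distinct strings. By Theorem 2(b), restrict the coset to the bijections that match the two sets of strings. Then pass to the induced bijections between the new classes. The new group is a quotient of a subgroup of the old one.

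In a splitting step, first restrict to the bijections that preserve class sizes, again by Theorem 2(b). Extend them in all ways to the vertices of the classes being split. This extends the group by a product of symmetric groups of degree at most $t$.

At the end, restrict once more to size-preserving bijections, and then to the singleton classes. ∎

### 7.2 Proof of Theorem 1

**Decomposition.** We decompose each input graph into *pieces*. A piece is a connected vertex set $Z$ whose neighbourhood $S$ has fewer than $h$ vertices. Its graph $H$ is the subgraph induced on $Z\cup S$. The initial pieces are the connected components.

Given a piece, apply (G2) to $H[Z]$ to obtain $\chi$ and $X$. Extend $\chi$ to $H$ with fresh colours that record only membership in $S$, equality and adjacency.

For $v\in X$, the stable partition of $H$ restricts to a stable partition of $H[Z]$. So the closure of $v$ in $(H,\chi)$ contains $X$. It also contains $S$, which is a colour class of size less than $h\leq t$. Therefore
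$$D:=\operatorname{cl}_t^{H,\chi}(X)=\operatorname{cl}_t^{H,\chi}(v)\qquad\text{for all }v\in X,$$
and $D$ is invariant under isomorphisms of $(H,S)$.

Monotonicity and idempotence give $\operatorname{cl}_t^H(D)=D$. By (G1), the components of $H-D$ are again pieces. They are the *children* of $Z$. The sets $X$ of different pieces are disjoint and nonempty, so each input graph has at most $n$ pieces.

**Dynamic programming.** An *ordered piece* is a pair $(Z,\bar s)$, where $\bar s$ enumerates $S$. Two ordered pieces have the same *type* if some isomorphism of their graphs matches the enumerations. There are at most $2h!\,n$ ordered pieces in the two input graphs. We determine their types in order of increasing $|Z|$.

Consider ordered pieces $(Z_1,\bar s_1)$ and $(Z_2,\bar s_2)$. For a tuple $\bar u$ over $D_i$, let $\mu_i(\bar u)$ be the multiset of types of $(Z',\bar u)$, taken over the children $Z'$ of $Z_i$ whose neighbourhood is enumerated by $\bar u$. These multisets are already known, and at most $h!\,n$ of them are nonempty for each $i$.

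The two ordered pieces have the same type if and only if there is a bijection $\varphi:D_1\to D_2$ such that

1. $\varphi$ is an isomorphism from $H_1[D_1]$ to $H_2[D_2]$;
2. $\varphi(\bar s_1)=\bar s_2$;
3. $\mu_2(\varphi(\bar u))=\mu_1(\bar u)$ for all $\bar u$.

Necessity follows from the invariance of the decomposition. For sufficiency, fix one enumeration of each set that is the neighbourhood of a child. Match the children with that neighbourhood by type, and combine the resulting isomorphisms with $\varphi$.

Conditions 1–3 say that $\varphi$ maps one set of at most $n^2+h!\,n+1$ coloured tuples onto another. Encode a tuple $(u_1,\dots,u_j)$ of colour $\kappa$ as the string with entry $(\kappa,i)$ at $u_i$ and a blank elsewhere.

Fix $v_1\in X_1$. An isomorphism of the ordered pieces preserves the pair colourings and sends $v_1$ to some $v_2\in X_2$. For each $v_2$, compute the coset of Lemma 16, and use Theorem 2(b) to decide whether it contains a bijection satisfying conditions 1–3. This decides equality of the two types in time $f(h)n^{O(1)}$.

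Finally, the input graphs are isomorphic exactly when their connected components have the same multiset of types. The total running time is $f(h)n^{O(1)}$, with $f$ computable. ∎
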